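\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\ce}{\mathcal E}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\ck}{\mathcal K}

\begin{document}

\title[Soliton resolution for the Benney system]{On the soliton resolution for the integrable Benney system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Benney system for resonant short and long waves on the line, in the case without cubic self-interaction, also known as the Yajima--Oikawa system. We prove soliton resolution for every solution in the energy space $H^1\times L^2$, with no assumption on the size, the decay or the spectrum of the data. As $t\to\infty$, the solution splits into a stationary long wave, at most countably many clusters of solitons with a common speed, and a remainder which tends to zero in the uniformly local energy norm. The solitons correspond exactly to the zeros of an analytic function computed from the data. For a dense $G_\delta$ set of data, each cluster is a single solitary wave. The proof uses Hardy space bounds for Jost solutions in place of an inverse scattering transform.
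\end{abstract}

\maketitle

\section{Introduction}

This article concerns the large time behavior of the solutions of
\begin{equation}\label{sys}
\left\{\begin{array}{l}
iu_t+u_{xx}=uv+\beta|u|^2u,\qquad (t,x)\in\R\times\R,\\
v_t=(|u|^2)_x.
\end{array}\right.
\end{equation}
Here $u$ is the complex envelope of a short wave and $v$ is a real long wave. The model goes back to Benney \cite{B}. \emph{We take $\beta=0$ throughout.} In this form, \eqref{sys} describes resonant capillary-gravity waves \cite{DR} and Langmuir waves coupled to ion sound \cite{YO}, and it has a Lax pair \cite{YO,Ma}.

We write $q=(u,v)$. The energy space is $X=H^1(\R;\C)\times L^2(\R;\R)$, and the basic conserved quantities are
$$
M=\int|u|^2,\qquad E=\int|u_x|^2+v|u|^2,\qquad P=\int v^2+2\Im(u\bar u_x).
$$
We use the following facts about the Cauchy problem, see \cite{GTV,TH} and \cite[Section 3.3]{CC}. Each $q_0\in X$ generates a global solution $q\in C(\R;X)$, which conserves $M,E,P$ and depends continuously on $q_0$ on bounded time intervals. Data in $H^\infty$ give $H^\infty$ solutions. Since $\|v\|_2^2\le P+2M^{1/2}\|u_x\|_2$ and $\|u_x\|_2^2\le E+CM^{3/4}\|v\|_2\|u_x\|_2^{1/2}$, every solution is bounded in $X$.

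Much of the work on the dynamics of \eqref{sys} deals with the neighborhood of one traveling wave. Orbital stability of solitary waves was proved in \cite{L,GC}. Angulo, Corcho and Hakkaev \cite{ACH} proved orbital stability of periodic dnoidal waves in a range of parameters. Hakkaev, Stanislavova and Stefanov \cite{HSS} studied the spectral stability of dnoidal and snoidal waves by index counting. One reason to ask which waves are stable is the expectation that an arbitrary solution on the line eventually breaks up into such waves and radiation. This is the soliton resolution conjecture, and it is the question we address.

For integrable equations, the usual approach is through a Riemann--Hilbert problem. It gives precise asymptotics, but it needs spatial decay and assumptions on the scattering data; see \cite{BJM} for the focusing NLS. For \eqref{sys}, the closest work that we know is that of Wang, Yang and Zhu \cite{WYZ}, who develop this approach and derive long-time asymptotics for rapidly decaying data. Other methods have recently given soliton resolution for the Benjamin--Ono equation \cite{GGM,GG} and for integrable reflectionless solutions of KdV \cite{Ec}, and a form of modified scattering for all $L^2$ solutions of the defocusing NLS \cite{Ch}.

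We are not aware of an earlier resolution theorem for \eqref{sys} in the energy space. In that setting $v$ need not be integrable, so the classical scattering matrix is not defined. One must also allow for infinitely many eigenvalues, multiple eigenvalues and spectral singularities.

\subsection{Solitary waves}
For $k=\xi+i\eta$, with $\xi\ge0$, $\eta>0$, and for $\gamma\in\R$, let
$$
S_{k,\gamma}(x)=\left(2\sqrt{\xi}\,\eta\, e^{i\gamma+i\xi x}\operatorname{sech}(\eta x),\ -2\eta^2\operatorname{sech}^2(\eta x)\right).
$$
Then $S_{k,\gamma+|k|^2t}(x-2\xi t)$ solves \eqref{sys}. For $\xi>0$, these are the infinite period limits of the dnoidal waves of \cite{ACH,HSS}, with speed $c=2\xi$. For $\xi=0$, they are wells at rest with no short wave. Note also that $(0,v)$ is a stationary solution for every $v\in L^2$.

\subsection{The spectral problem}
A direct computation shows that \eqref{sys} is the compatibility condition for
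\begin{equation}\label{laxx}
Y_x=\begin{pmatrix}0&1&0\\ v-\la&0&-\frac12u\\ i\bar u&0&0\end{pmatrix}Y,\qquad Y=\begin{pmatrix}\psi\\ \psi_x\\ \chi\end{pmatrix},
\end{equation}
and
\begin{equation}\label{laxt}
Y_t=\begin{pmatrix}-i\la&0&-\frac i2u\\ \frac12|u|^2&-i\la&-\frac i2u_x\\ \bar u_x&-\bar u&0\end{pmatrix}Y.
\end{equation}
Let $\la=k^2$, with $k$ in the upper half-plane $\C_+$. Let $V$ be a real primitive of $v$, and put
$$
\Phi=kx-\frac{V}{2k},\qquad e_\pm=(1,\pm ik,0)^T,\qquad e_0=(0,0,1)^T.
$$
We show in Section \ref{sec:2} that \eqref{laxx} has unique solutions $Y_\pm=e^{\pm i\Phi}y_\pm(x;k)$ with $y_\pm\to e_\pm$ as $x\to\pm\infty$, and that
$$
\lim_{x\to-\infty}y_+(x;k)=a(k)e_+ .
$$
The function $a(k)=a(k;q)$ is analytic in $\C_+$ and is conserved by the flow. We denote by $\Sigma(q)$ the family of its zeros, repeated according to multiplicity. They satisfy $\Re k\ge0$. Next, put
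$$
k^*=-\bar k,\qquad f^\#(k)=\overline{f(k^*)},\qquad d=a^\#,\qquad \theta=a/d .
$$
We identify the quadrant $\Omega=\{\Re k>0,\ \Im k>0\}$ with the half-plane $\Im\la>0$. We will see that $\theta$ is analytic there, with $|\theta|\le1$.

\begin{definition}\label{def}
We say that $Q\in X$ is reflectionless if, for a.e. real $k$, the complex lines spanned by $y_+(x;k+i\epsilon)$ and $y_-(x;-k+i\epsilon)$ have the same limit as $\epsilon\downarrow0$.

We say that $Q$ is a soliton cluster of speed $c\ge0$ if it is reflectionless, $\theta$ is a (possibly empty) Blaschke product in $\la$, and $2\Re k=c$ for all $k\in\Sigma(Q)$. Its order is the number of elements of $\Sigma(Q)$.
\end{definition}

{\bf Remark:} Proposition \ref{prop:cl} justifies the name. The only cluster of order zero is $0$, and those of order one are translates of the waves $S_{k,\gamma}$. A cluster of order $N<\infty$ is an $N$-soliton potential in the usual algebraic sense (compare \cite{DKMM}): its Jost solution is proportional to $e^{ikx}$ times a polynomial in $k$. Clusters of infinite order are analogous to the infinite solitons of \cite{GKZ}. The mass of any cluster is exactly the sum of the masses of the waves $S_{k,0}$, $k\in\Sigma(Q)$.

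\subsection{Main results}
We measure the remainder in the uniformly local energy norm
$$
\|q\|_{ul}=\sup_{y\in\R}\|q\|_{H^1(y,y+1)\times L^2(y,y+1)} .
$$
It controls $\|u\|_{L^\infty}$. Convergence in $X_{loc}$ means convergence in $H^1\times L^2$ on every bounded interval.

\begin{theorem}[Soliton resolution in the energy space]\label{theo:1}
Let $\beta=0$, $q_0\in X$, and let $q$ be the corresponding solution of \eqref{sys}. There is $v_\infty\in L^2$ such that $q(t)\to Q^0:=(0,v_\infty)$ in $X_{loc}$ as $t\to\infty$.

Moreover, every sequence $t_n\to\infty$ has a subsequence for which the following holds. There are at most countably many non-zero soliton clusters $Q^\ell$, $\ell\geq1$, of speeds $c^\ell$, and points $x_n^\ell$, with $x_n^0=0$, such that
\begin{equation}\label{res}
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|q(t_n)-\sum_{0\le\ell\le J}Q^\ell(\cdot-x_n^\ell)\Big\|_{ul}=0 .
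\end{equation}
In addition:
\begin{enumerate}
\item $x_n^\ell/t_n\to c^\ell$ for $\ell\ge1$, and $|x_n^\ell-x_n^m|\to\infty$ for $\ell\ne m$.
\item $\Sigma(q_0)$ is the union of the families $\Sigma(Q^\ell)$, $\ell\ge0$, counting multiplicities. The family $\Sigma(Q^0)$ is purely imaginary, and each $Q^\ell$, $\ell\ge1$, of speed zero has order one.
\item In the same double limit, the mass of the remainder in \eqref{res} tends to
$$
M(q_0)-8\sum_{k\in\Sigma(q_0)}\Re k\,\Im k .
$$
\end{enumerate}
\end{theorem}

Clusters cannot be avoided in this generality, since solitons of equal speed form breathers \cite{Ma}. For generic data, we obtain a sum of solitary waves, in continuous time.

\begin{theorem}[Resolution into solitary waves]\label{theo:2}
Let $\mathcal G$ be the set of $q_0\in X$ for which the zeros of $a$ in $\Omega$ are simple and have distinct real parts. Then $\mathcal G$ is a dense $G_\delta$ subset of $X$.

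Let $q_0\in\mathcal G$, and let $k_1,k_2,\dots$ enumerate $\Sigma(q_0)\setminus\Sigma(Q^0)$. Then there are real functions $x_j(t),\gamma_j(t)$ with $x_j(t)/t\to2\Re k_j$ and
$$
\lim_{N\to\infty}\limsup_{t\to\infty}\Big\|q(t)-(0,v_\infty)-\sum_{j\le N}S_{k_j,\gamma_j(t)}(\cdot-x_j(t))\Big\|_{ul}=0 .
$$
\end{theorem}

\begin{corollary}[Decay criterion]\label{cor}
Let $q_0\in X$. If $a$ has no zero in $\Omega$, then $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$. Otherwise, $\liminf_{t\to\infty}\|u(t)\|_{L^\infty}>0$.
\end{corollary}

{\bf Remark:} By Theorem \ref{theo:1}(3), the remainder keeps the mass which is not carried by solitons, so it should not be expected to vanish in the norm of $X$. We do not give an asymptotic formula for this radiation, nor a rate of convergence. The proof uses the Lax pair and does not apply to $\beta\ne0$.

We now describe the plan of the proof and the origin of its tools. In Section \ref{sec:2}, we study \eqref{laxx} for $L^2$ potentials. The Jost solutions are constructed in the manner of Hartman and Wintner \cite{HW}. The main estimate is a Hardy space bound up to the real axis, which we obtain from compactly supported potentials, in the spirit of Deift and Killip \cite{DK}. The use of $a(i\ka)$ to control high frequencies follows \cite{KVZ}. Section \ref{sec:3} describes the clusters.

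In Section \ref{sec:4}, we show that every limit of $q(t_n,\cdot+x_n)$ with $t_n,|x_n|\to\infty$ is a cluster, and we deduce the theorems. The principle that such limits should be reflectionless is due to Remling \cite{R1} for translations; see \cite{Ko,R2} for integrable flows. Here the spectral problem is not self-adjoint, and we must also exclude singular inner factors of $\theta$; compare the rogue waves of infinite order of the focusing NLS \cite{BLM,BM}. The delicate case is a point mass at a frequency which travels with the observer. We remove it by a Wronskian argument, modeled on the classical proof that the Pad\'e table of the exponential function is normal.

\section{Preliminaries}\label{sec:2}

\subsection{Some function theory}
Let $\varrho=(1+|\la|^2)/\Im\la$. We call a family of analytic functions on $\Omega$ \emph{moderate} if $|f|\le C\varrho^N$, with common constants $C,N$. Under a conformal map onto the unit disc, $1/\varrho$ is comparable to the distance to the boundary. Moderate families are stable under sums, products and $\p_\la$, and $k^{\pm1}$ are moderate. By the Borel--Carath\'eodory inequality, a family which is bounded at one point and satisfies $\Re f\le C\varrho^N$ is moderate.

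Let $\Delta$ be an open triangle or a disc. We write $\mathcal N$, $\mathcal N^+$ and $E^2$ for its Nevanlinna class, its Smirnov class, and its Hardy space with respect to arc length. We recall the following facts from \cite[Chapters 2, 3, 10]{Du}.
\begin{itemize}
\item A non-zero $f\in\mathcal N$ has finite non-zero boundary values a.e.
\item Functions with positive real part belong to $\mathcal N^+$.
\item If $f\in\mathcal N^+$ has boundary values in $L^2$ (in $L^\infty$), then $f\in E^2$ ($f$ is bounded).
\item If a bounded sequence in $E^2$ converges pointwise, then the limit is in $E^2$ and the boundary values converge weakly in $L^2(\p\Delta)$.
\end{itemize}
We call a sequence $f_n\in\mathcal N$ \emph{tame} if $\omega f_n$ is bounded in $E^2$ for some fixed bounded analytic $\omega\not\equiv0$. Multiplication by a fixed element of $\mathcal N$ preserves tameness. If $f_n\in\mathcal N^+$, we may replace $\omega$ by its outer factor. Therefore,
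\begin{equation}\label{T}
\text{the limit of a tame sequence in $\mathcal N^+$ belongs to $\mathcal N^+$.}
\end{equation}
For vectors and matrices, these notions are understood entry by entry.

Finally, fix $\la_0\in\R$ and put $z=-1/(\la-\la_0)\in\C_+$. Let $\mathcal P$ be the algebra of analytic functions of $z\in\C_+$ which are polynomially bounded in each half-plane $\Im z\ge h>0$. It contains the moderate functions and the entire functions of $\la$. For scalar or vector valued $f\in\mathcal P$, let
$$
\mu(f)=-\limsup_{s\to\infty}s^{-1}\log|f|_{z=is}.
$$
Suppose that $f\not\equiv0$ is scalar and $|f|\le C|z+i|^N$ for $\Im z\ge h$. Then $e^{i\mu(f)z}$ is the exponential factor in the canonical factorization of $f/(z+i)^N$ in this half-plane, see \cite[Chapter 6]{RR}. Hence $0\le\mu(f)<\infty$, $\mu(fg)=\mu(f)+\mu(g)$, and the bound improves to $|f|\le C|z+i|^Ne^{-\mu(f)(\Im z-h)}$. It follows that $\mu(\p_\la f)\ge\mu(f)$, and that
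\begin{equation}\label{M}
\text{if $\{f_n\}$ is moderate, $f_n\to f$ and $\mu(f_n)\ge m$ for all $n$, then $\mu(f)\ge m$.}
\end{equation}

\subsection{Jost solutions}
In this subsection and the next one, we only assume that $q\in\cl^2:=L^2(\R;\C)\times L^2(\R;\R)$. The fundamental matrix $\cm(x;\la)$ of \eqref{laxx}, with $\cm(0;\la)=I$, is entire in $\la$, has determinant one, and is of exponential type in $k$.

Let $k\in\C_+$. Write $Y=e^{i\Phi}y$, $y=Ae_++Be_-+De_0$, and $\nu=v/(2ik)$. Then \eqref{laxx} becomes
\begin{equation}\label{ABD}
\begin{aligned}
A'&=\nu B-\frac{uD}{4ik},\\
B'&=-2(ik+\nu)B-\nu A+\frac{uD}{4ik},\\
D'&=-(ik+\nu)D+i\bar u(A+B).
\end{aligned}
\end{equation}
Put $W=(B,|k|^{-1/2}D)$, $\|y\|^2=|A|^2+|W|^2$ and $p=|v|/|k|+|u|/|k|^{1/2}$. We have $|A'|\le Cp|W|$ and
$$
-\p_x\|y\|^2\le-2\Im k\,|W|^2+Cp|W|\,\|y\|\le-\Im k\,|W|^2+\frac{Cp^2}{\Im k}\|y\|^2 .
$$
For $x'\le x$, let $T(x',x)$ be the propagator of \eqref{ABD} from $x$ to $x'$, and let $\delta^2=(\Im k)^{-1}\int_{x'}^xp^2$. The last inequality bounds both $\|y(x')\|^2$ and $\Im k\int_{x'}^x|W|^2$ by $e^{C\delta^2}\|y(x)\|^2$. Using Cauchy--Schwarz for $A$ and Duhamel's formula for $W$, we get
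\begin{equation}\label{Test}
\|T(x',x)\|\le e^{C\delta^2},\qquad \|T(x',x)-T_0(x-x')\|\le C\delta e^{C\delta^2},
\end{equation}
where $T_0(s)=\operatorname{diag}(1,e^{2iks},e^{iks})$.

As $s\to\infty$, $T_0(s)$ tends to $\pi_+=\operatorname{diag}(1,0,0)$. Thus \eqref{Test} shows that $T(x',x)$ has limits as $x\to\infty$ and as $x'\to-\infty$, locally uniformly in $k$. They satisfy $T(x',\infty)=T(x',\infty)\pi_+$ and $T(-\infty,\infty)=a(k)\pi_+$ for a scalar $a(k)$. We set $y_+(x)=T(x,\infty)e_+$. This solution tends to $e_+$ at $+\infty$ and to $ae_+$ at $-\infty$. Every solution of \eqref{ABD} which is bounded at $+\infty$ is a multiple of it. Since $A$ is constant where $q=0$,
\begin{equation}\label{trunc}
\text{the coordinate $A$ of $y_+(x;k)$ equals $a(k;q1_{(x,\infty)})$.}
\end{equation}
The same argument, run from the left, produces $y_-$. The vectors $y_\pm$ never vanish, are analytic in $k$ and continuous in $q\in\cl^2$, and commute with translations. Also, $a\to1$ as $\Im k\to\infty$, uniformly on bounded subsets of $\cl^2$.

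Consider the Hermitian form
$$
[Y,Z]=-i(Y_2\bar Z_1-Y_1\bar Z_2)+\tfrac12Y_3\bar Z_3
$$
on $\C^3$. It has two positive squares and one negative square. Adjoints of matrices will refer to this form. If $Y,Z$ solve \eqref{laxx} with parameters $\la,\la'$, then
\begin{equation}\label{green}
\p_x[Y,Z]=i(\la-\overline{\la'})Y_1\bar Z_1,\qquad\text{so that}\qquad \p_x[Y,Y]=-2\Im\la\,|Y_1|^2 .
\end{equation}
We define a third solution $Y_0=y_0$, analytic in $k$, by
\begin{equation}\label{y0}
[Z,y_0(k)]=\frac1{4ik^*}\det\big(y_-(k^*),y_+(k^*),Z\big),\qquad Z\in\C^3 .
\end{equation}
It solves \eqref{laxx} because the right-hand side is constant whenever $Z$ is a solution with parameter $\bar\la$. Evaluating the constants $[Y_j(k),Y_l(k^*)]$ at $\pm\infty$, we find
$$
y_-(+\infty)=d\,e_-,\qquad y_0(-\infty)=d\,e_0,\qquad y_0(+\infty)=a\,e_0,
$$
and, for $j,l\in\{+,0,-\}$,
\begin{equation}\label{pair}
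[y_j(k),y_{-l}(k^*)]=m_j\delta_{jl},\qquad m_+=2ka,\quad m_0=\tfrac12ad,\quad m_-=-2kd .
\end{equation}
Therefore the matrices
$$
\Pi_j(x;k)Z=m_j^{-1}[Z,y_{-j}(x;k^*)]\,y_j(x;k)
$$
are rank one projections, meromorphic in $\C_+$, with $\Pi_++\Pi_0+\Pi_-=I$ and $\Pi_j(k^*)=\Pi_{-j}(k)^*$.

The next lemma will allow us to count the zeros of $a$.

\begin{lemma}\label{le:split}
(a) Let $q_n$ be bounded in $\cl^2$. Assume that $q_n(\cdot+x_n^\ell)\to Q^\ell$ in $L^2_{loc}$ for $0\le\ell\le J$, where $|x_n^\ell-x_n^m|\to\infty$ for $\ell\ne m$. Let $r_{n,R}$ be equal to $0$ on the intervals $|x-x_n^\ell|\le R$ and to $q_n$ elsewhere. Then, for $k\in\C_+$,
$$
\lim_{R\to\infty}\limsup_{n\to\infty}\Big|a(k;q_n)-a(k;r_{n,R})\prod_{\ell\le J}a(k;Q^\ell)\Big|=0 .
$$

(b) Given $K$ and a compact set $\ck\subset\C_+$, there are $\varepsilon,C>0$ with the following property. If $\|q\|_{\cl^2}\le K$ and $\sup_y\|q\|_{L^2(y,y+1)}\le\varepsilon$, then $C^{-1}\le|a(k;q)|\le C$ on $\ck$.
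\end{lemma}

\begin{proof}
(a) Factor $T(-\infty,\infty)$ at the points $x_n^\ell\pm R$. All factors are bounded, by \eqref{Test}. As $n\to\infty$ and then $R\to\infty$, the factor across the $\ell$th interval tends to $a(k;Q^\ell)\pi_+$ for $q_n$, and to $\pi_+$ for $r_{n,R}$. The other factors are the same for both potentials.

(b) For the solution $y_+$, let $w=|W/A|$. As long as $w\le1$ on $(x,\infty)$, \eqref{ABD} gives
$$
w(x)\le C\int_x^\infty e^{-(s-x)\Im k}p(s)\,ds\le C\varepsilon .
$$
For small $\varepsilon$, this holds for all $x$ by continuity, and then $\|w\|_2\le C$. Hence $|\log a|\le\int|A'/A|\le C\int pw\le C$.
\end{proof}

\subsection{Spectral information about the Lax problem}
For $k\in\Omega$ and $Z\in\C^3$, put
$$
F_j=\frac{y_j}{d},\qquad \tilde F_j=\frac{y_{-j}^\#}{d},\qquad h_Z=[(I-2\Pi_-)Z,Z].
$$
In this notation, $\Pi_j$ is the product of a column and a row,
\begin{equation}\label{row}
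\Pi_j=F_j\Lambda_j,\qquad \Lambda_j=\frac{d^2}{m_j}\big[\,\cdot\,,\overline{\tilde F_j}\,\big],\qquad \frac{m_j}{d^2}=\big[F_j,\overline{\tilde F_j}\,\big],\qquad \frac{m_0}{d^2}=\frac\theta2 .
\end{equation}
Note that $F_0\to e_0$ as $x\to-\infty$, and $\tilde F_0\to e_0$ as $x\to+\infty$.

\begin{proposition}\label{prop:sign}
In $\Omega$ we have $d\ne0$, $|\theta|\le1$, and $\Re h_Z>0$ for $Z\ne0$. The zeros of $a$ on the imaginary axis are simple, and $y_+$ is parallel to $y_-$ at each of them. The functions $\log d$, $F_0$, $\Pi_-$ and $\theta\Pi_+$ form moderate families for $x\in\R$ and $\|q\|_{\cl^2}\le K$.
\end{proposition}

\begin{proof}
Let $k\in\Omega$. The solution $Y_-(k)$ decays at $-\infty$, and $Y_+(k^*)$ decays at $+\infty$. By \eqref{green}, both are negative vectors for $[\cdot,\cdot]$ at every $x$. The orthogonal complement of a negative vector is positive definite. Hence $m_-\neq0$, that is $d\ne0$. In particular, $a$ has no zeros with $\Re k<0$. Also, if $Z''=\Pi_-Z$ and $Z'=Z-Z''$, then
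$$
\Re h_Z=[Z',Z']-[Z'',Z'']>0 .
$$

Choose a point of $\Omega$, depending only on $K$, at which $|d-1|\le1/2$. By \eqref{Test}, $\log|d|\le C\varrho^N$ in $\Omega$. Thus $\log d$ and $h_Z$ are moderate, and so is $\Pi_-$, by polarization.

Write $F_0=(\psi,\psi_x,\chi)^T$. By \eqref{green},
$$
1-|\theta|^2=4\Im\la\,\|\psi\|_2^2 .
$$
So $|\theta|\le1$, and $\|\psi\|_2$ is bounded by a power of $\varrho$. The same follows for $\chi=1+i\int_{-\infty}^x\bar u\psi$ in $L^\infty$. It then follows for $\|\psi\|_{H^2}$, from $\psi''=(v-\la)\psi-\frac12u\chi$ and interpolation. Hence $F_0$ is moderate, and $\tilde F_0$ is treated in the same way. By \eqref{row}, $\theta\Pi_0$ is moderate, and so is $\theta\Pi_+=\theta(I-\Pi_-)-\theta\Pi_0$.

Finally, let $a(i\eta)=0$. Here $k=k^*$, so by \eqref{pair} the form vanishes on the span of $y_+$ and $y_-$. This span is therefore one-dimensional. The order of the zero equals the order of the pole of $\Pi_-$ at $i\eta$. A function with positive real part in $\Omega$ can have at most a simple pole at that point.
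\end{proof}

We now prove the basic estimate up to the real axis.

\begin{proposition}\label{prop:hardy}
Given $K$, there is $\alpha>0$ with the following property. Let $\Delta\subset\Omega$ be the isosceles triangle with base $[b_1,b_2]\subset(0,\infty)$ and base angles $\alpha$. Then there is a bounded outer function $\omega$ on $\Delta$, continuous and non-zero on $\overline\Delta\setminus\{b_1,b_2\}$, such that
$$
\|\omega F_j(x;\cdot)\|_{E^2}+\|\omega\tilde F_j(x;\cdot)\|_{E^2}\le C
$$
for $j\in\{+,0,-\}$, all $x\in\R$ and all $\|q\|_{\cl^2}\le K$.
\end{proposition}

We call such triangles admissible.

\begin{proof}
By truncation and weak compactness, we may assume that $q$ has compact support. Then $y_j$ and $d$ continue analytically to $k\ne0$.

Let $k\in[b_1,b_2]$. The form $[Y,Z]$ is now constant for any two solutions. On either side of the support, a solution equals $Ae^{i\Phi}e_++Be^{-i\Phi}e_-+De_0$ with constant coefficients. The matrix which maps the left coefficients to the right ones preserves $2k|A|^2-2k|B|^2+\frac12|D|^2$, and its diagonal entry in the negative direction is $d$. By the polar decomposition in $U(2,1)$, we have $|d|\ge1$, and this matrix and its inverse have norm at most $C|d|$. It follows that each of the six solutions $Y_j(\pm k)$ has size at most $C|d|$ on both sides of the support. For $Y_0(\pm k)$ we use \eqref{y0}, in which one of the two Jost solutions is $O(1)$ on each side.

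Fix $x$ and $Z\in\C^3$. Put $Z''=\Pi_-^*Z$ and $Z'=Z-Z''$, and extend these vectors from the point $x$ as solutions. Then $Z''$ is parallel to $Y_+(-k)$, $Z'$ is orthogonal to $Y_-(k)$, and again $\Re h_Z=[Z',Z']-[Z'',Z'']$. To the left of the support, $Z'\in\operatorname{span}(e_+,e_0)$, so $|Z'|^2\le C[Z',Z']$ there. To the right, $Z''\in\C e_-$, so $|Z''|^2\le-C[Z'',Z'']$ there. Let $Y$ be one of the six solutions. Evaluating $[Y,Z']$ on the left and $[Y,Z'']$ on the right, we get
$$
|[Y(x),Z]|^2\le C|d|^2\,\Re h_Z .
$$
The function $\Re h_Z$ is positive and harmonic in $\Omega$, and it is at most $C|Z|^2$ at a fixed point. By the Poisson formula, $\int_{b_1}^{b_2}\Re h_Z\,dk\le C|Z|^2$. Thus $F_j$ and $\tilde F_j$ are uniformly bounded in $L^2(b_1,b_2)$.

By \eqref{Test} and Proposition \ref{prop:sign}, $|F_j|+|\tilde F_j|\le\exp(C\varrho^N)$ in $\Omega$, for some $N\geq 1$. Take $\alpha=\pi/(4N)$ and
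$$
\omega=\exp\left(-C_1(k-b_1)^{-N}-C_1(b_2-k)^{-N}\right).
$$
Both powers have argument in $[-\pi/4,\pi/4]$ on $\Delta$, so $\omega$ is bounded and outer. For large $C_1$, the functions $\omega F_j$ and $\omega\tilde F_j$ are uniformly bounded on the two upper sides. Each of them is bounded in $\Delta$, so its $E^2$ norm is its $L^2(\p\Delta)$ norm.
\end{proof}

In particular, $F_j$, $\tilde F_j$ and $\Pi_j$ have boundary values a.e. on $(0,\infty)$, and both $(F_j)_j$ and $(\overline{\tilde F_j})_j$ are bases of $\C^3$ there. By \eqref{row}, $\Pi_j$ is self-adjoint exactly when $F_j$ is parallel to $\overline{\tilde F_j}$. Definition \ref{def} asks for this when $j=\pm$. Since the three projections add up to $I$,
\begin{equation}\label{refl}
\text{$q$ is reflectionless}\iff\text{two of the $\Pi_j$ are self-adjoint at a.e. $k>0$.}
\end{equation}
In that case all three are self-adjoint. The condition does not depend on $x$.

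\subsection{Time evolution}
Let $q(t)$ be a solution in $X$. From now on, we use the primitive
$$
V(t,x)=\int_0^xv_0+\Theta(t,x),\qquad \Theta(t,x)=\int_0^t|u(s,x)|^2ds,\qquad t\ge0.
$$
Since $\|\Theta(t)\|_1=Mt$ and $\Theta_x=v-v_0$ is bounded in $L^2$, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{V}
|V(t,x)|\le C(|x|^{1/2}+t^{1/3}).
\end{equation}
Put $\vt_\pm=\pm\Phi-k^2t$ and $\vt_0=0$.

\begin{proposition}\label{prop:ev}
The function $a(k;q(t))$ does not depend on $t$. For each $(t,x)$, there is an invertible matrix $\ce(t,x;\la)$, entire in $\la$, such that
\begin{equation}\label{ev}
\ce(t,x;k^2)\,y_j(0,0;k)=e^{i\vt_j(t,x;k)}y_j(t,x;k),\qquad k\in\C_+,\quad j\in\{+,0,-\}.
\end{equation}
\end{proposition}

\begin{proof}
For an $H^\infty$ solution, let $\ce$ solve \eqref{laxx} and \eqref{laxt}, with $\ce(0,0)=I$. Then $\det\ce=e^{-2i\la t}$. As $|x|\to\infty$, we have $\Theta(t,x)\to0$ and
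$$
\ce(t,x)\ce(0,x)^{-1}\to\operatorname{diag}(e^{-i\la t},e^{-i\la t},1).
$$
Hence $e^{-i\vt_j}\ce\,y_j(0,0)$ has the same limits at $x=\pm\infty$ as $y_j(0,x)$. This proves \eqref{ev} for $j=\pm$, and the conservation of $a$. It also proves \eqref{ev} for $j=0$, since the bounded solutions of \eqref{laxx} are multiples of $y_0$ when $ad\ne0$.

Let $f(t)=\int_0^1|\ce(t,x)|^2dx$. For bounded $x$ and $\la$, \eqref{laxx} gives $|\ce(t,x)|^2\le Cf(t)$. Then \eqref{laxt} gives $f'\le C\int_0^1(1+|u_x|)|\ce|^2\le Cf$. The constants depend on the solution only through its norm in $X$. The general case follows by approximation and Montel's theorem.
\end{proof}

\begin{proposition}\label{prop:comp}
Uniformly on bounded subsets of $X$, as $\ka\to\infty$,
\begin{equation}\label{exp}
a(i\ka)=1+\frac{iM}{4\ka^2}-\frac1{8\ka^3}\Big(P-\int\frac{s^2|\hat v(s)|^2}{s^2+4\ka^2}ds\Big)+O(\ka^{-4}),
\end{equation}
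where $\hat v$ is the unitary Fourier transform. For each solution, the set $\{q(t,\cdot+y):t\ge0,\ y\in\R\}$ is precompact in $X_{loc}$.
\end{proposition}

\begin{proof}
Let $k=i\ka$, so that $\nu=-v/(2\ka)$, and let $R_m=(m\ka-\p_x)^{-1}$. For $y_+$, \eqref{ABD} reads
$$
A'=\nu B+\frac{uD}{4\ka},\qquad B=R_2\Big(\nu A+2\nu B+\frac{uD}{4\ka}\Big),\qquad D=R_1\big(\nu D-i\bar u(A+B)\big).
$$
By \eqref{Test}, $A-1$, $B$ and $\ka^{-1/2}D$ are $O(\ka^{-1})$ in $L^\infty$. The equations now give, in turn, $\|D\|_2+\|D\|_\infty=O(\ka^{-1})$, $\|B\|_2=O(\ka^{-2})$ and $\|A-1\|_\infty=O(\ka^{-2})$. Hence
$$
\|B-R_2\nu\|_2+\|D+iR_1\bar u\|_2=O(\ka^{-3}),
$$
and
$$
1-a=\int A'=\int\nu R_2\nu-\frac i{4\ka}\int uR_1\bar u+O(\ka^{-4}).
$$
Since $R_1=\ka^{-1}+\ka^{-2}\p_x+\ka^{-2}\p_xR_1\p_x$, this is \eqref{exp}.

As $a,M,P$ are conserved, \eqref{exp} shows that $\sup_t\int_{|s|>\ka}|\hat v(t,s)|^2ds\to0$ as $\ka\to\infty$. To treat $u$, assume first that the solution is smooth. Let $U(t)$ be the unitary propagator of $i\psi_t+\psi_{xx}=v\psi$, and let
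$$
L(t)\psi=-\psi_{xx}+v\psi-\tfrac12u\chi,\qquad \chi=i\int_{-\infty}^x\bar u\psi .
$$
If $\psi$ solves this linear equation, then $\chi_t=\bar u_x\psi-\bar u\psi_x$ and $(i\p_t+\p_x^2-v)(u\chi)=2i(|u|^2)_x\psi$. It follows that $L(t)U(t)=U(t)L(0)$. The norm $\|L(t)\psi\|_2+\|\psi\|_2$ is uniformly equivalent to the $H^2$ norm. So $U(t)$ is uniformly bounded on $H^2$, and on $H^1$ by interpolation. Since $u(t)=U(t)u_0$, the part of $u(t)$ with frequencies $|s|>\ka$ has $H^1$ norm at most
$$
C\ka^{-1}\|g\|_{H^2}+C\|u_0-g\|_{H^1},
$$
for any $g\in H^2$. By approximation, this holds for all solutions in $X$. Thus the high frequencies of $q(t)$ are uniformly small in $X$, and Rellich's theorem applies.
\end{proof}

\section{Soliton clusters}\label{sec:3}

\begin{lemma}\label{le:inner}
Let $Q$ be reflectionless. For $Z\neq0$, the function $h_Z$ extends analytically to $\Re k>0$, with positive real part. For a.e. $k>0$, we have $|\theta|=1$ and $F_0=\theta\overline{\tilde F_0}$.
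\end{lemma}

\begin{proof}
By \eqref{refl}, the bounded harmonic function $\arg h_Z$ vanishes a.e. on $(0,\infty)$. Schwarz reflection of $\log h_Z$ gives the first claim.

As $x\to\pm\infty$, $h_Z$ converges in $\Omega$ to its value for the zero potential. By Vitali's theorem, the convergence is locally uniform in $\Re k>0$. For $k>0$ and $Z=Ae_++Be_-+De_0$, the limit is the positive form $2k|A|^2+2k|B|^2+\frac12|D|^2$.

For a.e. $k>0$, the vector $Z=F_0(x;k)$ satisfies $h_Z=[F_0,F_0]$, and this number is independent of $x$. By Proposition \ref{prop:hardy}, $F_0(x;\cdot)\rightharpoonup e_0$ in $L^2_{loc}(0,\infty)$ as $x\to-\infty$. Weak lower semicontinuity, applied on arbitrary compact subsets of $(0,\infty)$, gives $[F_0,F_0]\ge\frac12$ a.e. Letting $x\to+\infty$, we get the same inequality for $\overline{\tilde F_0}$. The two vectors are parallel, and their product is $\theta/2$, by \eqref{row}. Hence $|\theta|\ge1$. Since $|\theta|\le1$, equality holds throughout, and $F_0=\theta\overline{\tilde F_0}$.
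\end{proof}

\begin{proposition}\label{prop:cl}
Let $Q$ be a soliton cluster, with $\Sigma(Q)=\{k_j\}$. Then
\begin{equation}\label{mass}
M(Q)=8\sum_j\Re k_j\,\Im k_j .
\end{equation}
If $Q$ has order $N<\infty$, then \eqref{laxx} has a solution $e^{ikx}\mathbf p(x;k)$, where $\mathbf p$ is a polynomial in $k$, $\mathbf p_1$ is monic of degree $N$, $\deg\mathbf p_3<N$, and
\begin{equation}\label{BA}
[\mathbf p(k),\mathbf p(\bar k)]=2k\prod_{j=1}^N(k-k_j)(k-\bar k_j).
\end{equation}
If $N=0$, then $Q=0$. If $N=1$, then $Q$ is a translate of $S_{k_1,\gamma}$ for some $\gamma$.
\end{proposition}

\begin{proof}
The $k_j$ are bounded, and $\theta\to1$ as $\Im k\to\infty$. So $\theta=\prod(\la-k_j^2)/(\la-\bar k_j^2)$, with $\sum\Im k_j^2<\infty$. At $k=i\ka$, this product is $1+2i\ka^{-2}\sum\Im k_j^2+o(\ka^{-2})$. By \eqref{exp}, it also equals $1+iM/(2\ka^2)+O(\ka^{-3})$. This proves \eqref{mass}.

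Let $N<\infty$. We first show that $\Pi_+$ is rational in $k$. The function $\theta$ is rational. By Lemma \ref{le:inner}, $F_0(k)$ and $\theta(k)\overline{\tilde F_0(\bar k)}$ have the same boundary values from the two sides of $(0,\infty)$. They are locally of Hardy class, so they continue each other analytically. Thus $\Pi_0$ continues across $(0,\infty)$. So does $\Pi_-$, by Lemma \ref{le:inner}, and hence so does $\Pi_+$.

Recall that $\Pi_+(k^*)=\Pi_-(k)^*$. We conclude that $\Pi_+$ extends meromorphically to $\C\setminus\{0\}$, with $\Pi_+(\bar k)=\Pi_+(k)^*$ and $\Pi_+(-k)=\Pi_-(k)$. Its poles are exactly the $2N$ points $k_j,\bar k_j$, with multiplicities. By Proposition \ref{prop:sign}, the analytic function $\Pi_+\prod(k-k_j)(k-\bar k_j)$ is bounded by a constant times a power of $(|k|+|k|^{-1})/|\sin(2\arg k)|$. The mean of its $\log^+$ on the circle $|k|=r$ is therefore $O(1+|\log r|)$. By subharmonicity, it is a Laurent polynomial. Thus $\Pi_+$ is rational. Its pole at $0$ is at most simple, because $\Re h_Z>0$ in the half-plane $\Re k>0$.

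For each $x$, choose a polynomial vector $\mathbf p(x;k)$ without zeros which spans the range of $\Pi_+$. By \eqref{Test}, $y_+=(1+o(1),\,ik+o(k),\,o(1))^T$ as $k\to i\infty$. We may therefore take $\mathbf p_1$ monic, of some degree $n$. Then $\mathbf p_2$ has leading term $ik^{n+1}$, and $\deg\mathbf p_3<n$. Self-adjointness on the real axis gives
$$
\Pi_+Z=\frac{[Z,\mathbf p(\bar k)]}{[\mathbf p(k),\mathbf p(\bar k)]}\,\mathbf p(k).
$$
The denominator has leading term $2k^{2n+1}$, and its zeros are exactly the poles of $\Pi_+$. There are $2N$ or $2N+1$ of those. Hence $n=N$, and \eqref{BA} holds.

Next, $\cm(x;k^2)\mathbf p(0;k)=g(k)\mathbf p(x;k)$, where $g$ is entire, of exponential type, and has no zeros. Comparison with $Y_+$ shows that $g(k)e^{-ikx}\to1$ as $k\to i\infty$. So $g=e^{ikx}$, and $e^{ikx}\mathbf p$ is a solution.

If $N=0$, then $\psi=e^{ikx}$ and $\chi=0$, and \eqref{laxx} forces $u=v=0$. If $N=1$, write $k_1=\xi+i\eta$, $\psi=e^{ikx}(k+f(x))$ and $\chi=e^{ikx}b(x)$. Comparing powers of $k$ in \eqref{laxx}, we get $b=\bar u$, $\bar u'=if\bar u$ and $v=2if'$. Then \eqref{BA} gives $f=-\xi+iw$, where $w$ is real and
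$$
w'+w^2=\eta^2,\qquad |u|^2=4\xi w' .
$$
A constant $w$ would give $Q=0$, for which $a=1$. So $w=\eta\tanh\eta(x-x_0)$, and $Q$ is a translate of $S_{k_1,\gamma}$.
\end{proof}

Conversely, the last formulas give a solution of \eqref{laxx} for the potential $S_{k_1,\gamma}$. From it we read off
\begin{equation}\label{aS}
a(k;S_{k_1,\gamma})=\frac{k-k_1}{k-\bar k_1}\,e^{2i\eta/k}.
\end{equation}

\section{Asymptotic analysis of the solutions}\label{sec:4}

We fix a solution $q$ with data $q_0\in X$. The symbols $a,d,\theta$ refer to $q_0$. The next proposition is the core of the paper.

\begin{proposition}\label{prop:main}
Let $t_n\to\infty$, $x_n\in\R$ and $V_n=V(t_n,x_n)$. Assume that
$$
|x_n|+|V_n|\to\infty,\qquad q(t_n,\cdot+x_n)\to Q\neq0\quad\text{in }X_{loc}.
$$
Then $x_n/t_n$ has a limit $c\in[0,\infty)$, and $Q$ is a soliton cluster of speed $c$. If $c=0$, then $\Sigma(Q)$ is a single point $i\eta$, and $x_n+V_n/(2\eta^2)$ is bounded.
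\end{proposition}

We first deduce the main results from it. Its proof is given in Section \ref{sec:proof}.

\subsection{Proof of Theorem \ref{theo:1} and Corollary \ref{cor}}
We begin with the existence of $v_\infty$. The function $\Theta(t,x)$ increases with $t$.

Suppose that $\Theta(t,0)$ is bounded. Since $\Theta_x$ is bounded in $L^2$, $\Theta(t,\cdot)$ converges locally uniformly, and $v(t)=v_0+\Theta_x$ has a weak limit $v_\infty$. For $0\le\phi\in C_c^\infty$, the function $\int\phi|u(t)|^2$ is integrable in $t$ and has a bounded derivative, so it tends to zero. By Proposition \ref{prop:comp}, $q(t)\to(0,v_\infty)$ in $X_{loc}$.

Suppose instead that $\Theta(t,0)\to\infty$. Proposition \ref{prop:main}, with $x_n=0$ and $V_n\to\infty$, shows that $q(t)$ has no non-zero limit point in $X_{loc}$. So the claim holds with $v_\infty=0$.

Now let $t_n\to\infty$ and $q_n=q(t_n)$. We start from $x_n^0=0$ and $Q^0=(0,v_\infty)$. Having chosen $x_n^\ell$ and $Q^\ell$ for $\ell\le J$, we put
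$$
\epsilon_J=\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup\left\{\|q_n\|_{H^1\times L^2(y,y+1)}:\ |y-x_n^\ell|\ge R\text{ for all }\ell\le J\right\}.
$$
If $\epsilon_J=0$, we stop. Otherwise, by Proposition \ref{prop:comp}, we can pass to a subsequence and find points $x_n^{J+1}$, diverging from the previous ones, such that
$$
q_n(\cdot+x_n^{J+1})\to Q^{J+1}\ \text{ in }X_{loc},\qquad \|Q^{J+1}\|_X\ge\epsilon_J/2 .
$$
Since $\sum_\ell\|Q^\ell\|_X^2\le\sup_n\|q_n\|_X^2$, we have $\epsilon_J\to0$. Along a diagonal subsequence, the upper limit in \eqref{res} is at most $\epsilon_J$. This proves \eqref{res}. For $\ell\ge1$ we have $|x_n^\ell|\to\infty$, so Proposition \ref{prop:main} applies. It shows that $Q^\ell$ is a cluster, that (1) holds, and that the clusters of speed zero have order one.

Let $\ck\subset\C_+$ be compact. For all large $J$, the potentials $r_{n,R}$ of Lemma \ref{le:split}(a) satisfy the hypothesis of Lemma \ref{le:split}(b), when $R$ and then $n$ are large. Since $a(k;q_n)=a(k)$, we obtain
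$$
C^{-1}\prod_{\ell\le J}|a(k;Q^\ell)|\le|a(k)|\le C\prod_{\ell\le J}|a(k;Q^\ell)|,\qquad k\in\ck .
$$
So $a$ and the product have the same zeros in the interior of $\ck$, with the same multiplicities. For the potential $Q^0$, the third component of $y_0$ is constant. Hence $a(\cdot;Q^0)=d(\cdot;Q^0)$, and this function has no zeros in $\Omega$. This proves (2).

As $n\to\infty$, the mass of the remainder tends to $M(q_0)-\sum_{\ell\le J}M(Q^\ell)$. Thus (3) follows from (2) and \eqref{mass}. Finally, by (2) and \eqref{mass}, some $Q^\ell$ has a non-zero first component if and only if $a$ has a zero in $\Omega$. As the sequence $t_n$ is arbitrary, \eqref{res} gives Corollary \ref{cor}. \qed

\subsection{Proof of Theorem \ref{theo:2}}
Let $q_0\in\mathcal G$. All zeros of $a$ are simple, by Proposition \ref{prop:sign}. In Theorem \ref{theo:1}, every cluster then has order one. By Proposition \ref{prop:cl}, the clusters are translates of waves $S_{k_j,\gamma}$, one for each $j$. In particular, $\sum_j\|S_{k_j,0}\|_X^2<\infty$.

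Fix a metric for $X_{loc}$. Since Theorem \ref{theo:1} applies to every sequence of times, we have
$$
\inf_{y,\gamma}\operatorname{dist}\big(q(t,\cdot+y),S_{k_j,\gamma}\big)\to0\qquad\text{as }t\to\infty.
$$
Choose $x_j(t),\gamma_j(t)$ which realize this infimum up to $1/t$.

Given $N$ and $t_n\to\infty$, pass to a subsequence as in Theorem \ref{theo:1}, on which the $e^{i\gamma_j(t_n)}$, $j\le N$, converge. By \eqref{res}, along a further subsequence, each $x_j(t_n)-x_n^\ell$ converges for some $\ell$. Then $Q^\ell$ is a translate of some $S_{k_j,\gamma}$. By \eqref{aS}, it is the unique profile which carries $k_j$. It follows that $x_j(t_n)/t_n\to2\Re k_j$. It also follows that the upper limit of the norm in Theorem \ref{theo:2} is at most $\sup_{j>N}\|S_{k_j,0}\|_{ul}$. This bound does not depend on the sequence, and it tends to zero as $N\to\infty$.

It remains to show that $\mathcal G$ is a dense $G_\delta$. For a compact set $\ck\subset\Omega$, let $\mathcal G_\ck$ be the set of potentials whose zeros in $\ck$ are simple and have distinct real parts. It is open, by Hurwitz's theorem. By Baire's theorem, it suffices to show that it is dense.

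Let $(u,v)\in X$ have compact support. After a translation, the support lies in $(-\infty,0)$. Replace $u$ by $u+sg$, where $g\in C_c^\infty(0,\infty)$ and $s$ is real. Then $a$ is analytic in $(k,s)$. The vector $y_-(0)$ does not change, and to first order in $s$ only the third component of $y_+(0)$ changes. By \eqref{pair},
$$
2k\,\p_sa|_{s=0}=-\frac i2\,\overline{\chi_-(k^*)}\int_0^\infty\bar g(x)e^{ikx}dx,
$$
where $\chi_-$ is the third component of $y_-(0)$. At a zero $k\in\Omega$ of $a$, we have $\chi_-(k^*)\ne0$. Otherwise $Y_-(k^*)$ would decay at both ends, which contradicts \eqref{green}.

Thus, by the choice of $g$, we can prescribe $\p_sa$ arbitrarily at the finitely many distinct zeros in $\ck$. First take all these values non-zero. Near each zero, the set $\{a=0\}$ is then the graph of a non-constant analytic function $s=s(k)$. So the zeros in $\ck$ are simple for small $s\ne0$. Now repeat the construction with the new potential, choosing the velocities $-\p_sa/\p_ka$ of the zeros to have distinct real parts. This produces an element of $\mathcal G_\ck$ arbitrarily close to $(u,v)$. \qed

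\subsection{Proof of Proposition \ref{prop:main}}\label{sec:proof}
We may pass to subsequences, since $c$ and $\eta$ will be determined by $Q$. We use the superscript $\circ$ for objects at $(t,x)=(0,0)$, the superscript $n$ for objects at $(t_n,x_n)$, and the superscript $\infty$ for their limits. Objects associated with the potential $Q$ carry the index $Q$, and are taken at $x=0$ unless stated otherwise. We write $\ce_n=\ce(t_n,x_n)$.

By \eqref{Test} and Montel's theorem, we may assume that $y_\pm(t_n,x_n+x;k)$ converge for each $x$, locally uniformly in $k$. The limits are bounded in $x$ and solve the equations for $y_\pm$ with potential $Q$. So they are multiples of the Jost solutions of $Q$. By \eqref{y0} and \eqref{pair}, there are analytic functions $a_\pm$, with $d_\pm=a_\pm^\#$, such that
\begin{equation}\label{lim}
y_+^\infty=a_+y_+^Q,\qquad y_-^\infty=d_-y_-^Q,\qquad y_0^\infty=a_-d_+y_0^Q,\qquad a=a_-a_Qa_+ .
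\end{equation}
By \eqref{trunc} and its analogue for $y_-$, the functions $a_\pm$ are limits of functions $a$ of truncated potentials. Hence $\theta_\pm=a_\pm/d_\pm$ satisfy $|\theta_\pm|\le1$ in $\Omega$, and $\theta=\theta_-\theta_Q\theta_+$.

Let $R_n=t_n+|x_n|$ and $R_n'=|x_n|+|V_n|$. We may assume that $(t_n,x_n)/R_n\to(\tau,\zeta)\neq0$ and $(x_n,V_n)/R'_n\to(\zeta_1,\zeta_2)\neq0$. By \eqref{V}, $V_n/R_n\to0$. Therefore, uniformly for $|k|$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{phase}
\frac{\Im\vt_\pm^n}{R_n\Im k}\to\pm\zeta-2\tau\Re k,\qquad
\frac{\Im(\vt_+^n-\vt_-^n)}{R_n'\Im k}\to2\zeta_1+\frac{\zeta_2}{|k|^2}.
\end{equation}

\subsubsection{The limit is reflectionless}
Each of the three limits in \eqref{phase} vanishes at most once on $(0,\infty)$. Any other point of $(0,\infty)$ is interior to the base of an admissible triangle $\Delta$ on whose closure none of them vanishes. We can then order the indices $+,0,-$ so that, whenever $l\succ j$, the functions $e^{i(\vt^n_l-\vt^n_j)}$ are bounded by $1$ in $\Delta$ for large $n$ and tend to zero there. By Proposition \ref{prop:hardy}, weakly in $L^2_{loc}(b_1,b_2)$,
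\begin{equation}\label{weak}
F_m^n\rightharpoonup F_m^\infty,\qquad e^{i(\vt^n_l-\vt^n_j)}F^n_m\rightharpoonup0\qquad(l\succ j,\ m\text{ arbitrary}),
\end{equation}
and the same holds for $\tilde F_m^n$. Since $\vt_{-j}(-k)=\vt_j(k)$, \eqref{ev} gives, a.e. on the base,
$$
\ce_nF_j^\circ=e^{i\vt_j^n}F_j^n,\qquad \ce_n\overline{\tilde F_j^\circ}=e^{i\vt_j^n}\overline{\tilde F_j^n}.
$$

Let $j$ be the lowest index. Expand $\overline{\tilde F_j^\circ}=\sum_l\gamma_lF_l^\circ$, with measurable coefficients $\gamma_l(k)$. Applying $e^{-i\vt_j^n}\ce_n$, we get
$$
\overline{\tilde F_j^n}=\gamma_jF_j^n+\sum_{l\succ j}\gamma_le^{i(\vt_l^n-\vt_j^n)}F_l^n .
$$
The coefficients do not depend on $n$. On any set where they are bounded, \eqref{weak} yields $\overline{\tilde F_j^\infty}=\gamma_jF_j^\infty$. If $j$ is the highest index, we expand $F_j^\circ$ in the basis $(\overline{\tilde F_l^\circ})_l$ instead, and use the complex conjugate of \eqref{weak}. Again $F_j^\infty$ and $\overline{\tilde F_j^\infty}$ are parallel a.e.

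By \eqref{lim}, $F_j^\infty$ and $\tilde F_j^\infty$ are multiples of $F_j^Q$ and $\tilde F_j^Q$ by non-zero functions in $\mathcal N$. So two of the projections $\Pi_j^Q$ are self-adjoint a.e. on the base. By \eqref{refl}, $Q$ is reflectionless.

By Lemma \ref{le:inner}, $|\theta_Q|=1$ for a.e. $\la>0$. On the half-line $\la<0$, that is for imaginary $k$, the function $\theta_Q=a_Q/a_Q^\#$ is analytic and unimodular. Also, $\theta_Q\to1$ as $\la\to i\infty$. Hence $\theta_Q$ is an inner function of $\la$, and its singular measure is carried by $[0,\infty)$.

\subsubsection{Zeros and singular measure away from the line $2\tau\Re k=\zeta$}
Let $\Delta$ be an admissible triangle, or a disc compactly contained in $\Omega$. Assume that $2\tau\Re k\ne\zeta$ on $\overline\Delta$. We claim that
\begin{equation}\label{Nplus}
1/\theta_Q\in\mathcal N^+(\Delta).
\end{equation}
The sequences $F_j^n$ and $\Lambda_j^n$ are tame. For a triangle this follows from Proposition \ref{prop:hardy} and \eqref{row}, and for a disc it is clear. By \eqref{phase}, we can write $\{+,0\}=\{j,l\}$, where $e^{i(\vt_l^n-\vt_j^n)}$ is bounded by $1$ in $\Delta$ for large $n$ and tends to zero. Then
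$$
e^{-i\vt_j^n}\ce_n(I-\Pi_-^\circ)=F_j^n\Lambda_j^\circ+e^{i(\vt_l^n-\vt_j^n)}F_l^n\Lambda_l^\circ .
$$
For any potential, $\Pi_-\in\mathcal N^+$, because $\Re h_Z>0$. So the left-hand side is in $\mathcal N^+$, while the right-hand side is tame. By \eqref{T}, $F_j^\infty\Lambda_j^\circ\in\mathcal N^+$.

Multiplying on the right by $e^{i\vt_j^n}\ce_n^{-1}$, we get $F_j^\infty\Lambda_j^n\in\mathcal N^+$. By \eqref{T} and \eqref{lim}, $\Pi_j^Q=F_j^\infty\Lambda_j^\infty\in\mathcal N^+$. Since $\Pi_0^Q+\Pi_+^Q=I-\Pi_-^Q$, we have $\Pi_0^Q\in\mathcal N^+$ for either value of $j$. Hence, for all $x,x'$,
$$
\cm_Q(x)\Pi_0^Q\cm_Q(x')^{-1}=\frac2{\theta_Q}F_0^Q(x)\big[\,\cdot\,,\overline{\tilde F_0^Q(x')}\,\big]\in\mathcal N^+ .
$$
Let $x\to-\infty$ and then $x'\to+\infty$. Both vectors tend to $e_0$, so two more applications of \eqref{T} give \eqref{Nplus}.

Applied to discs, \eqref{Nplus} shows that
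\begin{equation}\label{line}
2\tau\Re k=\zeta\qquad\text{for all }k\in\Sigma(Q)\cap\Omega .
\end{equation}
For a triangle, let $\mathcal S$ be the singular inner factor of $\theta_Q$ which corresponds to a compact subinterval of the open base. Then $1/\mathcal S$ belongs to $\mathcal N^+(\Delta)$ and has bounded boundary values. So it is bounded, and $\mathcal S$ is constant. We conclude that the singular measure of $\theta_Q$ is carried by at most two points, one of which is $\la=0$.

\subsubsection{There are no point masses}
Fix $\la_0\in\R$, and let $\mu$ be as in Section 2.1. We show that $\mu(\theta_Q)=0$, which excludes a point mass at $\la_0$.

For any potential $r\in\cl^2$, put
$$
\rho(x;k)=d(k;r1_{(x,\infty)}),\qquad G=y_+/\rho .
$$
At the point $x$, the truncated potential $r1_{(x,\infty)}$ has the same $y_+$ as $r$, and it has $y_-=e_-$. For the truncated potential, therefore,
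$$
\theta\Pi_+e_+=G,\qquad -2k\Pi_-Z=\rho^{-1}[Z,y_+(k^*)]\,e_- .
$$
By Proposition \ref{prop:sign}, the functions $\log\rho$, $G$ and $y_+^\#/\rho$ are moderate, uniformly in $x$ and for bounded $r$. We need two more facts about the untruncated potential.

The first one is that, for all $x$,
\begin{equation}\label{prim}
\mu(F_0(x))=\mu(G(x))=0 .
\end{equation}
Indeed, $\bar\rho$ is a coordinate of $y_+(k^*)$, by \eqref{trunc}, and $y_+^\#/\rho$ is moderate. So $|G(x)|$ is comparable to $|Y_+(x;k)|/|Y_+(x;k^*)|$, up to powers of $\varrho$. The matrices $\cm(x;\la)^{\pm1}$ are bounded near $\la_0$. Hence neither $\mu(F_0(x))$ nor $\mu(G(x))$ depends on $x$. Since $F_0\to e_0$ as $x\to-\infty$ and $G\to e_+$ as $x\to+\infty$, \eqref{prim} follows from \eqref{M}.

The second one is the identity
\begin{equation}\label{minor}
\det(F_0,G,Z)=i\theta\rho^{-1}[Z,y_+(k^*)],\qquad Z\in\C^3 .
\end{equation}
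It is equivalent to $\det(Y_0,Y_+,Z)=ia[Z,Y_+(k^*)]$. Both sides of this equality vanish for $Z=Y_0$ and $Z=Y_+$. For $Z=Y_-$, both are constant in $x$, and they agree at $+\infty$. By \eqref{minor}, each $2\times2$ minor of the pair $(F_0,G)$ is $\theta$ times a moderate function.

By \eqref{prim}, we can choose a constant linear form $\varphi$ on $\C^3$ such that $\mu=0$ for all four functions $\varphi(F_0^\circ)$, $\varphi(G^\circ)$, $\varphi(F_0^Q)$, $\varphi(G^Q)$. Indeed, we only have to avoid four proper subspaces of forms. Put
$$
f_n=\varphi(F_0^n)\varphi(G^\circ),\qquad g_n=\varphi(G^n)\varphi(F_0^\circ),\qquad \sigma_n=e^{i\vt_+^n}\rho^n/\rho^\circ .
$$
By \eqref{ev},
$$
H_n:=f_n-\sigma_ng_n=\varphi(\ce_nF_0^\circ)\varphi(G^\circ)-\varphi(\ce_nG^\circ)\varphi(F_0^\circ).
$$
This is a combination of the minors of $(F_0^\circ,G^\circ)$, with coefficients entire in $\la$. So $H_n\in\mathcal P$ and $\mu(H_n)\ge\mu(\theta)$.

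We cannot pass to the limit in $H_n$, since $\sigma_n$ may be exponentially large. We eliminate $\sigma_n$ by differentiating. With $'=\p_\la$,
$$
w_n:=f_n'g_n-f_ng_n'-\frac{\sigma_n'}{\sigma_n}f_ng_n=H_n'g_n-H_n\Big(g_n'+\frac{\sigma_n'}{\sigma_n}g_n\Big),
$$
where
$$
\frac{\sigma_n'}{\sigma_n}=i\Big(\frac{x_n}{2k}+\frac{V_n}{4k^3}-t_n\Big)+(\log\rho^n)'-(\log\rho^\circ)' .
$$
The second expression for $w_n$ shows that $\mu(w_n)\ge\mu(\theta)$. The first one shows that the sequence $w_n/R_n$ is moderate. By \eqref{lim}, $F_0^n\to\theta_-F_0^Q$ and $G^n\to\theta_+G^Q$. Hence
$$
\frac{w_n}{R_n}\to-i\Big(\frac\zeta{2k}-\tau\Big)\,\theta_-\theta_+\,\varphi(F_0^Q)\varphi(G^Q)\varphi(F_0^\circ)\varphi(G^\circ).
$$
The factor in parentheses is not identically zero, and it has $\mu=0$. By \eqref{M} and the additivity of $\mu$,
$$
\mu(\theta_-)+\mu(\theta_+)\ge\mu(\theta)=\mu(\theta_-)+\mu(\theta_Q)+\mu(\theta_+).
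$$
Thus $\mu(\theta_Q)=0$. As $\la_0$ was arbitrary, $\theta_Q$ is a Blaschke product.

\subsubsection{Imaginary zeros and conclusion}
Suppose that $a_Q(i\eta)=0$. By \eqref{lim} and Proposition \ref{prop:sign}, $i\eta$ is a simple zero of $a$. So $a_\pm(i\eta)\ne0$, and both vectors $y_\pm^\infty(i\eta)$ are non-zero. At $k=i\eta$ we have $y_+^\circ=\gamma y_-^\circ$ with $\gamma\ne0$, and \eqref{ev} gives
$$
e^{-2\eta x_n-V_n/\eta}\,y_+^n=\gamma y_-^n .
$$
Hence $x_n+V_n/(2\eta^2)$ is bounded. As $R_n'\to\infty$, this can hold for at most one $\eta$. As $V_n/R_n\to0$, it also forces $\zeta=0$ and $\tau=1$. By \eqref{line}, $a_Q$ then has no zeros in $\Omega$. So $Q$ is a cluster of speed zero and order one, and $x_n/t_n\to0$.

Suppose now that $a_Q$ has no imaginary zeros. If it had no zeros at all, $Q$ would be a cluster of order zero, and Proposition \ref{prop:cl} would give $Q=0$. So it has a zero in $\Omega$. By \eqref{line}, $\tau>0$, and all zeros satisfy $2\Re k=\zeta/\tau=\lim x_n/t_n$. Thus $Q$ is a cluster of this positive speed. \qed

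\begin{thebibliography}{99}

\bibitem{ACH} J. Angulo, A. J. Corcho, S. Hakkaev, \emph{Well-posedness and stability in the periodic case for the Benney system}, arXiv:1009.0944.

\bibitem{B} D. J. Benney, \emph{A general theory for interactions between short and long waves}, Stud. Appl. Math. 56 (1977), 81--94.

\bibitem{BLM} D. Bilman, L. Ling, P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, arXiv:1806.00545.

\bibitem{BM} D. Bilman, P. D. Miller, \emph{General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation}, arXiv:2408.05390.

\bibitem{BJM} M. Borghese, R. Jenkins, K. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 35 (2018), 887--920.

\bibitem{Ch} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

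\bibitem{CC} A. J. Corcho, J. C. Cordero, \emph{Uniform adiabatic limit of Benney type systems}, arXiv:2006.13874.

\bibitem{DK} P. Deift, R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.

\bibitem{DR} V. D. Djordjevic, L. G. Redekopp, \emph{On two-dimensional packets of capillary-gravity waves}, J. Fluid Mech. 79 (1977), 703--714.

\bibitem{DKMM} B. A. Dubrovin, I. M. Krichever, T. M. Malanyuk, V. G. Makhankov, \emph{Exact solutions of the time-dependent Schr\"odinger equation with self-consistent potentials}, Soviet J. Particles and Nuclei 19 (1988).

\bibitem{Du} P. L. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

\bibitem{Ec} J. Eckhardt, \emph{Long-time asymptotics for the Korteweg--de Vries equation with integrable reflectionless initial data}, arXiv:2311.01878.

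\bibitem{GG} L. Gassot, P. G\'erard, \emph{Infinite-order multisoliton solutions to the Benjamin--Ono equation and soliton resolution}, arXiv:2603.15419.

\bibitem{GGM} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{GKZ} F. Gesztesy, W. Karwowski, Z. Zhao, \emph{New types of soliton solutions}, arXiv:math/9210215.

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997), 384--436.

\bibitem{GC} B. Guo, L. Chen, \emph{Orbital stability of solitary waves of the long wave-short wave resonance equations}, Math. Methods Appl. Sci. 21 (1998), 883--894.

\bibitem{HSS} S. Hakkaev, M. Stanislavova, A. Stefanov, \emph{On the stability of the periodic waves for the Benney system}, arXiv:2204.01628.

\bibitem{HW} P. Hartman, A. Wintner, \emph{Asymptotic integrations of linear differential equations}, Amer. J. Math. 77 (1955), 45--86.

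\bibitem{KVZ} R. Killip, M. Vi\c san, X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018), 1062--1090.

\bibitem{Ko} S. Kotani, \emph{On limit set of KdV flow: an extension of Remling theorem}, arXiv:1304.6785.

\bibitem{L} Ph. Lauren\c cot, \emph{On a nonlinear Schr\"odinger equation arising in the theory of water waves}, Nonlinear Anal. 24 (1995), 509--527.

\bibitem{Ma} Y.-C. Ma, \emph{The complete solution of the long-wave--short-wave resonance equations}, Stud. Appl. Math. 59 (1978), 201--221.

\bibitem{R1} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011), 125--171.

\bibitem{R2} C. Remling, \emph{Generalized reflection coefficients}, arXiv:1406.1481.

\bibitem{RR} M. Rosenblum, J. Rovnyak, \emph{Topics in Hardy classes and univalent functions}, Birkh\"auser, 1994.

\bibitem{TH} M. Tsutsumi, S. Hatano, \emph{Well-posedness of the Cauchy problem for the long wave-short wave resonance equations}, Nonlinear Anal. 22 (1994), 155--171.

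\bibitem{WYZ} D.-S. Wang, Y. Yang, X. Zhu, \emph{Riemann--Hilbert problem and long-time asymptotics of the Yajima--Oikawa equation}, arXiv:2507.15645.

\bibitem{YO} N. Yajima, M. Oikawa, \emph{Formation and interaction of sonic-Langmuir solitons: inverse scattering method}, Progr. Theoret. Phys. 56 (1976), 1719--1739.

\end{thebibliography}

\end{document}
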